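# Bouncing and expanding solutions near unstable Lane–Emden stars

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Euler–Poisson equations with pressure $K\rho^\gamma$ and a physical vacuum boundary when $\kappa=4-3\gamma>0$ is small. We follow both sides of the radial instability of the Lane–Emden star into the nonlinear regime, for open sets of data accumulating at the star. Outward perturbations give global classical solutions that expand linearly. Inward perturbations do not lead to the expected direct collapse. The radius decreases to order $\kappa^2\exp(-4\pi\omega_1/(\Omega\sqrt\kappa))$, where $\omega_1$ and $\Omega$ are frequencies of order one. The star then bounces and returns close to equilibrium, remaining classical throughout. The bounce is caused by an exponentially small sound wave that the infall itself emits. We determine the size of this wave by continuing the unstable orbit to complex time.

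## 1. Introduction

A self-gravitating polytropic gas in $\mathbb R^3$ obeys the Euler–Poisson equations
$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla P=-\rho\nabla\Psi,\qquad \Delta\Psi=4\pi\rho, \tag{1.1}
$$
where $P=K\rho^\gamma$ and $\Psi$ vanishes at infinity. For $\frac65<\gamma<\frac43$, the Lane–Emden stars have a growing radial mode (S.-S. Lin [14]) and are nonlinearly unstable (J. Jang [12]). G. Chen and Z. Lin [3] showed that the local unstable manifold consists of an outward and an inward orbit. We ask where these two instabilities lead.

M. Cheng, X. Cheng and Z. Lin [4] constructed global weak solutions in a set $\mathcal I_\mu$ of data on the outward side. They proved that the support expands, provided that a global strong solution exists. Global classical expanding solutions are known in other regimes, for example for $\gamma=\frac43$ (M. Hadžić and J. Jang [11]) and for large outward velocities [2].

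On the inward side one expects collapse. The last remark of [4] asks about collapse in the corresponding set $\mathcal B_\mu$ in three dimensions. Z. Lin and X. Wu [15] point out that no collapse from data arbitrarily close to the star is known. Existing constructions concern $\gamma=\frac43$ [7], white dwarfs [1], or solutions far from equilibrium [9, 10].

We treat both sides for $\gamma$ close to $\frac43$. Put $\kappa=4-3\gamma$ and $n=1/(\gamma-1)$. Let $\Theta$ solve $\Theta''+2\Theta'/x+\Theta^n=0$ with $\Theta(0)=1$ and $\Theta'(0)=0$, and let $x_1$ be its first zero. Set
$$w(z)=\Theta(x_1\sqrt z),\qquad g=-2w_z,\qquad 0\le z\le1.$$
After a rescaling, which changes $K$, any Lane–Emden star has density $\rho_*(x)=x_1^2w(|x|^2)^n/4\pi$ and pressure $\rho_*w/(n+1)$.

A spherically symmetric flow of the same mass carries the particle $x$ to $R(t,z)x$, where $z=|x|^2$. Its density is $\rho_*/J$ with $J=R^2(R+2zR_z)$, and (1.1) becomes
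$$
R_{tt}=F(R)=F_p+F_g,\qquad F_p=-\frac{2R^2}{(n+1)w^n}\,\partial_z\big(w^{n+1}J^{-\gamma}\big),\qquad F_g=-\frac g{R^2}. \tag{1.2}
$$
Let $d\varpi$ be the probability measure proportional to $z^{3/2}w^n\,dz$, with inner product $\langle\cdot,\cdot\rangle$. Put $q=z(1-z)$ and define the spaces $X^k$ by
$$\|v\|_k^2=\sum_{j\le k}\int q^j|\partial_z^jv|^2\,d\varpi .$$
We have $F=-\nabla(\mathcal U+\mathcal W)$, and the conserved energy is
$$
E=\tfrac12\|R_t\|_0^2+\mathcal U+\mathcal W,\qquad \mathcal U=\frac n{n+1}\int \frac wzJ^{1-\gamma}d\varpi,\qquad \mathcal W=-\int \frac gR\,d\varpi .
$$
By a *classical solution* we mean one with $(R,R_t)$ continuous in $X^8\times X^7$ and $R,J>0$. By Lemma 2.1, $u$ and $\rho^{\gamma-1}$ are then $C^1$ up to the boundary, and the physical vacuum condition holds.

The star is $R=1$, and
$$
DF(1)=-L+\kappa g,\qquad Lv=-\frac4{n\,z^{3/2}w^n}\,\partial_z\big(z^{5/2}w^{n+1}v_z\big).
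$$
Let $0=\omega_0^2<\omega_1^2<\cdots$ be the eigenvalues of $L$, with orthonormal eigenfunctions $e_j$. Let $\phi>0$ be the normalized growing mode, so that $DF(1)\phi=\lambda^2\phi$ with $\lambda>0$. Define
$$\Omega^2=\langle g,1\rangle,\qquad \varepsilon=\Omega\sqrt\kappa,\qquad a(t)=\langle R(t),1\rangle .$$
Both $\omega_1$ and $\Omega$ have positive limits as $\kappa\to0$. For data $(R_0,R_1)$, the size and the unstable component are
$$d=\|R_0-1\|_8+\|R_1\|_7,\qquad \Lambda=\langle\lambda(R_0-1)+R_1,\phi\rangle .$$

Our first result concerns inward perturbations.

**Theorem 1.1.** *There are $\gamma_0<\frac43$ and $C>0$ such that, for each $\gamma\in(\gamma_0,\frac43)$, the following holds for all sufficiently small $d>0$. If $\Lambda\le-d^{3/2}$, then (1.2) has a unique classical solution on an interval $[0,t_r]$, and:*

1. *$\|R/a-1\|_8\le C\kappa^{1/4}$ on $[0,t_r]$;*
2. *the smallest size reached by the star satisfies*
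$$C^{-1}\kappa^2e^{-4\pi\omega_1/\varepsilon}\le\min_{[0,t_r]}a\le C\kappa^2e^{-4\pi\omega_1/\varepsilon};$$
3. *at $t=t_r$, we have $R_t>0$ on $[0,1]$ and $\|R-1\|_8+\|R_t\|_7\le C\kappa^{1/4}$.*

Our second result concerns outward perturbations.

**Theorem 1.2.** *For the same $\gamma$ and all sufficiently small $d>0$, data with $\Lambda\ge d^{3/2}$ give a unique global classical solution, and $\|R/a-1\|_8\le C\kappa^{1/2}$. As $t\to\infty$, both $R_t$ and $R/t$ converge in $X^6$ to a function $R_\infty>0$ with $\frac12\|R_\infty\|_0^2=E$. In particular, the radius grows linearly and the maximal density is of order $t^{-3}$.*

**Corollary 1.3.** *Let $\gamma\in(\gamma_0,\frac43)$, and take the data $(\alpha^3\rho_*(\alpha x),0)$ with $\alpha$ close to $1$. If $\alpha<1$, the solution is classical for all time and expands. If $\alpha>1$, it bounces and returns as in Theorem 1.1.*

*Proof.* Here $d=|\alpha^{-1}-1|$ and $\Lambda=\lambda(\alpha^{-1}-1)\langle1,\phi\rangle$. ∎

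**Remark 1.4.** These dilations lie in $\mathcal I_\mu$ for $\alpha<1$ and in $\mathcal B_\mu$ for $\alpha>1$. Thus the strong instability proved in [4] holds in this range without the assumption of global regularity. The simplest candidates for collapse in $\mathcal B_\mu$, on the other hand, have their infall reversed at a depth that is uniform as $d\to0$.

**Remark 1.5.** Theorem 1.1 excludes collapse during the first infall. It does not exclude collapse after $t_r$, and it does not cover $\gamma$ far from $\frac43$. We do not estimate $\gamma_0$. The compression in part 2 is far beyond the range in which a real star is polytropic.

The proofs go as follows.

- We split the motion into the slow variable $\ell=-\log a$ and fast acoustic modes. Under expansion the acoustic modes are damped, which gives Theorem 1.2. Under contraction their relative amplitude grows like $a^{-1/4}$, as found in the linear theory of P. Goldreich and S. Weber [7].

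- The infall is adiabatic to every order in $\kappa$, but the slow motion has singularities at complex times. Comparing two analytic solutions near these singularities shows that the first overtone is excited with amplitude of order $\varepsilon^{3/2}e^{-\pi\omega_1/\varepsilon}$. This follows Lazutkin's approach to separatrix splitting [6], used for semilinear Klein–Gordon equations in [8]. Our equation is quasilinear and degenerate. We recover the lost derivative by integrating along slanted complex paths, in the spaces of G. Da Prato and P. Grisvard [5].

- The wave grows until it stops the infall. The bounce lasts as long as the time scale on which a wave of that size could form a shock. We exclude this by proving that the first overtone belongs to a finite cluster of resonant modes.

**Notation.** Constants in $\lesssim$, $\sim$ and $O(\cdot)$ are independent of the small parameter $\kappa$, except in Section 6. We write $\Pi v=v-\langle v,1\rangle$ and $f=\Pi g$, and $\Pi_1$ is the projection onto $e_1$. For a pair $y=(V,N)$, put $|y|=\|V\|_7+\|N\|_6$ and $\mathcal Jy=(-N,LV)$.

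Section 2 collects the linear and local theory, and Section 3 treats expansion. Section 4 determines the emitted wave, and Section 5 proves the bounce. Both theorems are deduced in Section 6.

## 2. Preliminaries

### 2.1. Weighted spaces

The Lane–Emden equation reads $2zg_z+3g=x_1^2w^n$. Hence $g$ is positive and strictly decreasing. By induction, the $j$-th derivatives of $g$ and $w/(1-z)$ are $O(1+(1-z)^{n+1-j})$. These functions and their reciprocals are therefore bounded in $X^8$.

**Lemma 2.1.** *Let $0\le m\le6$.*

1. *The operators $\partial_z$ and $q\partial_z^2$ map $X^{m+2}$ to $X^m$. Also $X^5\subset C[0,1]$ and $\|uv\|_m\lesssim\|u\|_{\max(m,5)}\|v\|_m$.*
2. *The map $L+1:X^{m+2}\to X^m$ is an isomorphism, and $X^k=D(L^{k/2})$ for $k\le8$.*

*Proof.* Work near one endpoint, where $d\varpi\sim q^\alpha dz$ with $\alpha\in\{\frac32,n\}$. Iterating Hardy's inequality gives
$$\int q^{\alpha+i}|v^{(j)}|^2dz\lesssim\|v\|_k^2\qquad\text{if } j\le k,\quad i\ge2j-k,\quad \alpha+i\ge-\tfrac12. \tag{2.1}$$
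This proves the first assertion. Applying Cauchy–Schwarz to $v^{(j+1)}$ gives
$$|v^{(j)}|^2\lesssim q^{-(2j-k+\alpha+5/4)_+}\|v\|_k^2\qquad(j<k),$$
and continuity of $v$ when $k\ge5$.

Consider $u^{(j_1)}v^{(j_2)}$ with $j=j_1+j_2\le m$, and put $k=\max(m,5)$. If $j_1=k$, bound $v$ pointwise. Otherwise bound $u^{(j_1)}$ pointwise, and apply (2.1) to $v^{(j_2)}$ with $i=j-(2j_1-k+\alpha+\frac54)_+$. This is allowed because $k\ge\alpha+\frac54$ and $j_1<k$.

For part 2, take $X^1$ as the form domain and suppose that $Lv=h\in X^m$. Integrating from $z=1$ gives
$$v_z=c_1(z)\int_0^1t^n(c_2h)\big(1-t(1-z)\big)\,dt$$
near that endpoint, where $c_1,c_2$ are multipliers. This average is bounded on $X^m$ by Minkowski's inequality. The same argument works at $z=0$. Thus $v_z\in X^m$, and the equation gives $qv_{zz}\in X^m$. Hence $v\in X^{m+2}$, and induction completes the proof. ∎

The force $F$ is an analytic expression in $R$, $R_z$ and $qR_{zz}$. It is therefore holomorphic from a neighborhood of $1$ in $X^8$ to $X^6$. The operator $DF(R)$ is symmetric for real $R$, and Lemma 2.1 gives
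$$\|(DF(R)-DF(\bar R))v\|_m\lesssim\|R-\bar R\|_{\max(m,5)+2}\|v\|_{m+2},\qquad 0\le m\le6. \tag{2.2}$$
Perturbing the simple eigenvalue $0$ of $L$ by $\kappa g$ gives
$$\lambda=\varepsilon(1+O(\kappa)),\qquad \|\phi-1\|_8\lesssim\kappa. \tag{2.3}$$

### 2.2. The acoustic spectrum

**Lemma 2.2.** *For small $\kappa$, the number $f_1=\langle f,e_1\rangle$ is bounded away from zero. Moreover, there are $c>0$ and a finite set $\mathcal C\subset\{1,2,\dots\}$ containing $1$, both independent of $\kappa$, such that*
$$|\omega_l\pm\omega_j\pm\omega_k|\ge c\qquad(j,k\in\mathcal C,\quad l\ge1,\quad l\notin\mathcal C). \tag{2.4}$$

*Proof.* In the variable $x\in(0,x_1)$, set $d\zeta=\Theta^{-1/2}dx$, so that $\zeta\in(0,\zeta_1)$. Up to a constant factor, $L$ is unitarily equivalent to $-\partial_\zeta^2+\mathcal Q$, where
$$\mathcal Q=B_\zeta+B^2=\frac2{\zeta^2}+\frac{n^2-1/4}{(\zeta_1-\zeta)^2}+O(1),\qquad B=\Theta^{1/2}\Big(\frac2x+\frac{2n+1}4\frac{\Theta'}\Theta\Big).$$
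After rescaling the interval, Hardy's inequality shows that the quadratic form depends continuously on $\kappa$. The eigenvalues and eigenfunctions then do as well, so it suffices to treat $\kappa=0$.

The function $e_1$ has mean zero and changes sign exactly once, say at $z_1$. Since $g$ is strictly decreasing, $f_1=\langle g-g(z_1),e_1\rangle\neq0$.

Now $n=3$, and $B$ is meromorphic and odd about each endpoint. With $b_0=\pi/(2\zeta_1)$, the potential $\mathcal Q$ differs by a continuous function from the Jacobi potential
$$b_0^2\Big(\frac{2}{\sin^2 b_0\zeta}+\frac{35}{4\cos^2b_0\zeta}\Big).$$
The Jacobi eigenvalues are $4b_0^2(j+\frac{11}4)^2$. The squares of the normalized eigenfunctions converge weakly to $1/\zeta_1$, by Darboux's formula [17]. Since the spectral gaps tend to infinity, the eigenvalues for $\mathcal Q$ are
$$4b_0^2(j+\tfrac{11}4)^2+\bar{\mathcal Q}+o(1),$$
where $\bar{\mathcal Q}$ is the mean of the difference of the two potentials.

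The finite-part integrals of $B_\zeta$ and of the Jacobi potential vanish. By the Lane–Emden equation,
$$B^2\Theta^{-1/2}=\Big(-\frac{4\Theta^{1/2}}x-\frac{49\,\Theta'}{8\,\Theta^{1/2}}\Big)'-\frac{13\,\Theta'}{4x\,\Theta^{1/2}}-\frac{49}8\Theta^{5/2}.$$
The bracket is odd in $\zeta$ about both endpoints, so it contributes no finite part. Extend $\Theta$ by zero and use $\Theta\ge(1-x^2/6)_+$. We obtain
$$\zeta_1\bar{\mathcal Q}=\frac{13}2\int_0^\infty\frac{1-\sqrt\Theta}{x^2}\,dx-\frac{49}8\int_0^\infty\Theta^{5/2}dx\le\frac\pi{\sqrt6}\Big(\frac{13}4-\frac{735}{128}\Big)<0.$$
Thus, in suitable units, $\omega_j-j-\frac{11}4$ tends to zero and is nonzero for large $j$.

We claim that only finitely many relations $\omega_l=\omega_j+\omega_k$, with $j\ge k\ge1$, have all three frequencies in $\omega_1\mathbb N$. Otherwise $j\to\infty$ along a sequence of such relations.

- If also $k\to\infty$, then $l-j-k\to\frac{11}4$, which is impossible.
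- If $k$ is fixed, then $\omega_k=\lim(l-j)$ is an integer, so $\omega_1$ is rational. The numbers $\omega_j-j-\frac{11}4$ along the sequence then lie in a discrete lattice. They cannot tend to zero without vanishing.

Let $j_0\ge1$ bound all indices in these relations. The set $\mathcal C=\{1\le j\le j_0:\omega_j\in\omega_1\mathbb N\}$ satisfies (2.4). ∎

### 2.3. The rescaled equations

Write $R=aY$, with $a=e^{-\ell}$, $Y=1+\eta$ and $\langle\eta,1\rangle=0$. Introduce the time $ds=a^{-(3-\kappa)/2}dt$, and let a prime denote $d/ds$. Put
$$b=\ell',\qquad \beta=\tfrac{1+\kappa}2b,\qquad \nu=e^{\kappa\ell}-1,$$
$$G=F(Y)+\nu F_g(Y),\qquad \delta=\langle G,1\rangle,\qquad \mathcal N(\nu,\eta)=\delta\eta-\Pi G.$$
The forces $F_p$ and $F_g$ are homogeneous of degrees $\kappa-2$ and $-2$. Therefore (1.2) is equivalent to
$$Y''-\beta Y'-\big(b'+\tfrac{1-\kappa}2b^2\big)Y=G.$$
Set $V=\eta'$, $N=\mathcal N(\nu,\eta)$, $\mathcal M=\partial_\eta\mathcal N$ and $h=\partial_\nu\mathcal N$. We obtain
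$$
\ell'=b,\qquad b'=-\tfrac{1-\kappa}2b^2-\delta,\qquad V'=-N+\beta V,\qquad N'=\mathcal MV+\nu'h. \tag{2.5}
$$

On functions of mean zero, $\mathcal M=\mathcal L+\langle\,\cdot\,,G_Y1\rangle\eta$, where $\mathcal L=\delta-\Pi G_Y\Pi$ is symmetric. At $\eta=0$,
$$\mathcal N=\nu f,\qquad \mathcal L=\Pi\big(L-(\kappa+2\nu)g\big)-\nu\Omega^2.$$
This operator is uniformly positive for $-1\le\nu\le\nu_0$, if $\nu_0>0$ is small. For such $\nu$, and also for small complex $\nu$, the implicit function theorem recovers a small $\eta$ analytically from $(\nu,N)$. Moreover $\|\eta\|_8\sim\|N-\nu f\|_6$. So (2.5) is a closed system for $(\ell,b,y)$ with $y=(V,N)$, and its solutions give solutions of (1.2).

Put $\varrho=\kappa+|\nu|+\|\eta\|_8$. Taylor's formula and (2.2) give
$$
\begin{gathered}
|\delta+\nu\Omega^2|+\|\mathcal M-\mathcal L\|_{X^0\to X^8}\lesssim\varrho\|\eta\|_8,\qquad \|h-f\|_6\lesssim\|\eta\|_8,\qquad \|\partial_\eta\delta\|\lesssim\varrho,\\
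\|\mathcal M-L\|_{X^{m+2}\to X^m}\lesssim\varrho\ \ (m\le6),\qquad \|\mathcal L'\|_{X^{m+2}\to X^m}\lesssim|\nu'|+\|V\|_7\ \ (m\le5).
\end{gathered}\tag{2.6}
$$
The energy becomes
$$E=e^{(1-\kappa)\ell}\Big[\tfrac12\|V-bY\|_0^2+\mathcal U(Y)+(1+\nu)\mathcal W(Y)\Big]. \tag{2.7}$$
Here $\mathcal W(1)=-\Omega^2$ and, by homogeneity, $\mathcal U(1)=\Omega^2/(1-\kappa)$. The star has energy $E_*=\varepsilon^2/(1-\kappa)$.

The next lemma is a form of Kato's method [13].

**Lemma 2.3.** *Let $\mathcal L(s)$ be symmetric and uniformly positive on the orthogonal complement of $1$, or on that of $\phi$. Assume that it is uniformly an isomorphism $X^{m+2}\to X^m$ for $m\le6$, and that $\|\mathcal L'\|_{X^{m+2}\to X^m}\le\mu(s)$ for $m\le5$. Then*
$$V'=-N+\beta V+k_1,\qquad N'=\mathcal LV+k_2 \tag{2.8}$$
*is well posed in $X^7\times X^6$. For $j=0,6$, put*
$$E_j=\langle\mathcal L^{j+1}V,V\rangle+\langle\mathcal L^jN,N\rangle,\qquad Z_j=\big(E_j-\beta\langle\mathcal L^jN,V\rangle\big)^{1/2}.$$
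*Then $E_6\sim|y|^2$, and:*

(a) *if $\beta\le0$, then $(\sqrt{E_6})'\lesssim\mu|y|+|k|$;*

(b) *if $|\beta|$ is small, then $|Z_j'-\frac\beta2Z_j|\lesssim(\mu+|\beta'|)Z_j+|k|$.*

*Proof.* The pair $\mathcal L^3y$ solves (2.8) in $X^1\times X^0$, with an additional source of size $O(\mu|y|)$. It therefore suffices to treat $j=0$. By symmetry and interpolation, the quadratic form of $\mathcal L'$ is $O(\mu)$ on $X^1$.

Well-posedness and the energy identity are then the standard results for a wave equation with a time-dependent coercive form [16, Ch. 3, §8]. Up to the stated errors,
$$E_0'=2\beta\langle\mathcal LV,V\rangle,\qquad \langle N,V\rangle'=\langle\mathcal LV,V\rangle-\|N\|_0^2+\beta\langle N,V\rangle.$$
Both assertions follow. ∎

**Lemma 2.4.** *If $-1<\nu<\nu_0$ and $\|\eta\|_8+\|V\|_7$ is small, then (2.5) has a unique local solution in $X^7\times X^6$. It continues as long as $\nu\le\nu_0/2$, this norm stays small, and $\ell,b$ stay bounded.*

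*Proof.* Freeze the coefficients at the previous iterate. The equation for $N$ bounds $\|\eta'\|_7$, and hence $\mu$. So Lemma 2.3, applied to $(V,N-\nu f)$, bounds the iterates on a short interval.

At fixed $\nu$ we have
$$\|(\mathcal M(\eta)-\mathcal M(\tilde\eta))V\|_0\lesssim\|\eta-\tilde\eta\|_2\|V\|_7\lesssim\|N-\tilde N\|_0\|V\|_7,$$
and the dependence on $\nu$ is Lipschitz. The iteration therefore contracts in $X^1\times X^0$, and the same estimate gives uniqueness. The limit solves a linear system (2.8), so it is continuous in $X^7\times X^6$. ∎

## 3. Global expanding solutions

**Proposition 3.1.** *Fix $M\ge1$ and let $\kappa$ be small. Put $u=-\ell$, and suppose that initially*
$$0<u\le1,\qquad u'\ge\tfrac12\varepsilon u,\qquad \|\eta\|_8+\|V\|_7\le M\kappa u.$$
*Then $u$ is increasing, and the conclusions of Theorem 1.2 hold.*

*Proof.* Let $\bar\nu=\min(|\nu|,\varepsilon)$, $N_*=N-(\nu+\bar\nu)f$ and $y_*=(V,N_*)$. Then $\|\eta\|_8\lesssim|y_*|+\bar\nu$. We work on an interval where $u'>0$ and $|y_*|\le M_1\bar\nu$.

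By (2.6), $\delta\sim|\nu|$ when $\kappa$ is small. Since $(da/dt)^2=e^{-(1-\kappa)u}u'^2$, the equation for $b$ gives
$$\frac d{du}\Big(\frac{da}{dt}\Big)^2=2e^{-(1-\kappa)u}\delta. \tag{3.1}$$
Hence $u'\gtrsim\varepsilon\min(u,1)e^{u/3}$. It follows that
$$\int|\nu|\,ds\lesssim\varepsilon,\qquad \int(|\nu|-\bar\nu)\,ds\lesssim\varepsilon^{-1}e^{-c/\varepsilon},\qquad\int|\nu'|\,ds\le1.$$
The second integrand vanishes until $\bar\nu=\varepsilon$.

The equations for $y_*$ are
$$V'=-N_*+\beta V-(\nu+\bar\nu)f,\qquad N_*'=\mathcal MV+\nu'(h-f)-\bar\nu'f.$$
Lemma 2.3(a) and (2.6) show that $Z=\sqrt{E_6(y_*)}$ satisfies
$$Z'\lesssim(|\nu'|+M_1\bar\nu)Z+|\nu'|\bar\nu+\bar\nu'+(|\nu|-\bar\nu).$$
Since $\bar\nu$ is nondecreasing, Gronwall's inequality gives $|y_*|\lesssim M\bar\nu$. This improves the assumed bound if $M_1$ is a large multiple of $M$.

The solution therefore continues until $u\to\infty$, with $\|\eta\|_8\lesssim\varepsilon$. By (3.1), $da/dt$ increases to a finite positive limit. Thus $t\to\infty$ and $a$ grows linearly. Finally, $R_{tt}=a^{\kappa-2}G$ is integrable in $X^6$, while $\mathcal U(R)$ and $\mathcal W(R)$ tend to zero. This proves the remaining assertions. ∎

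## 4. The inward unstable orbit in complex time

### 4.1. The limiting separatrix

Let $\tau=\varepsilon s$, and let a dot denote $d/d\tau$. To leading order, the slow equation in (2.5) is $\ddot\ell+\frac12\dot\ell^2=\ell$. Its inward separatrix $\ell_0>0$ satisfies
$$p^2=\Gamma(\ell_0):=2(\ell_0-1+e^{-\ell_0}),\qquad p:=\dot\ell_0>0,\qquad \dot p=1-e^{-\ell_0}.$$

**Lemma 4.1.** *After a real translation of $\tau$, there is a small $\theta>0$ such that $\ell_0$ is holomorphic and $p\ne0$ in the region $|\operatorname{Im}\tau|<\pi+\theta|\operatorname{Re}\tau|$. In this region:*

1. *$|\ell_0|\sim|p|\sim e^{\operatorname{Re}\tau}$ as $\operatorname{Re}\tau\to-\infty$;*
2. *$e^{\ell_0}=(\frac12+o(1))(\tau\mp i\pi)^2$ and $p=(2+o(1))/(\tau\mp i\pi)$ as $\tau\to\pm i\pi$;*
3. *$\ell_0=\frac12\tau^2+O(|\tau|)$ and $p=\tau+O(1)$ as $\operatorname{Re}\tau\to+\infty$.*

*Proof.* Write $\ell=u+iv$ with $v>0$. Then $\Gamma$ is real exactly on the curves $u=\log(\sin v/v)$, where $2k\pi<v<(2k+1)\pi$. Along each curve,
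$$\frac{d\Gamma}{dv}=-\frac2v\big((v\cot v-1)^2+v^2\big)<0.$$
Thus $\Gamma\ge0$ exactly on arcs $C_k=\{2k\pi<v\le v_k\}$ of these curves, with $k\ge1$. Each arc comes from $u=-\infty$ and ends at a zero of $\Gamma$.

Remove the arcs from the upper half-plane. On the remaining simply connected domain, choose $\sqrt\Gamma$ with positive imaginary part. Let $T$ be a primitive of $1/\sqrt\Gamma$ that is real on $(0,\infty)$. Since $\sqrt\Gamma\approx\ell$ near $0$, we have $\operatorname{Im}T=\pi$ on $(-\infty,0)$.

The arcs divide the region $e^{-u}\ge C(1+|\ell|)$ into channels about the lines $v=(2k+1)\pi$, $k\ge0$. There $|\Gamma|\sim e^{-u}$, so $T=T_k+O(e^{u/2})$ in the $k$-th channel. Translate so that $T_0=i\pi$.

Go around $C_k$ from channel $k-1$ to channel $k$. On the way out, $v$ increases and $\sqrt\Gamma>0$. On the way back, $v$ decreases and $\sqrt\Gamma<0$. So $\operatorname{Im}T$ increases strictly. Consequently $\operatorname{Im}T>\pi$ on every arc, and $\operatorname{Im}T_k\ge\operatorname{Im}T_1>\pi$ for $k\ge1$.

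Now continue $\ell_0$ vertically from the real axis, so that $T(\ell_0)=\tau$. For $0<\operatorname{Im}\tau<\pi$, it cannot reach the boundary of the domain. For $\operatorname{Im}\tau\le\pi$, it cannot reach an arc. Unless $\tau\to i\pi$, it also stays out of the far ends of the channels. Then $|p|\lesssim1+|\ell_0|$, which prevents blow-up. Hence $\ell_0$ is holomorphic, with $p\ne0$, near every point of the closed strip $|\operatorname{Im}\tau|\le\pi$ except $\pm i\pi$.

Near $\ell=0$, the function $T-\log\ell$ is holomorphic. This gives part 1 and shows that $\ell_0$ is real on the half-lines $\operatorname{Im}\tau=\pm\pi$, $\operatorname{Re}\tau<0$. By reflection, $\ell_0$ extends to all of $\operatorname{Re}\tau<0$.

Parts 2 and 3 follow by inverting
$$T=i\pi-\sqrt2e^{\ell/2}\big(1+O(|\ell|e^u)\big)\qquad(u\to-\infty,\ |v|\le4\pi),$$
$$T=\sqrt{2\ell}+c+O(|\ell|^{-1/2})\qquad(\ell\to\infty,\ |\arg\ell|<\pi/3).$$
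These inversions hold in sectors. Compactness covers the rest of the region if $\theta$ is small. ∎

### 4.2. Two analytic solutions

Put $\tau_1=(20\pi\omega_1/\varepsilon)^{1/2}$. For a large constant $D$, define a sector and a rhombus by
$$\mathcal D^u=\{|\operatorname{Im}\tau|<\pi-\varepsilon D-\theta\operatorname{Re}\tau\},$$
$$\mathcal D^a=\{|\operatorname{Im}\tau|<\pi-\varepsilon D+\theta\min(\operatorname{Re}\tau,\,2\tau_1-\operatorname{Re}\tau)\}.$$
On both domains, $\varsigma:=\operatorname{dist}(\tau,\{\pm i\pi\})\gtrsim\varepsilon D$. We use the following weights.

| Region | $m$ | $m_0$ | $m_1$ | $m_2$ |
|---|---|---|---|---|
| $\operatorname{Re}\tau\le-1$ | $e^{\operatorname{Re}\tau/2}$ | $e^{\operatorname{Re}\tau/2}$ | $e^{\operatorname{Re}\tau/2}$ | $e^{\operatorname{Re}\tau/2}$ |
| $\lvert\operatorname{Re}\tau\rvert<1$ | $\varsigma^{-1}$ | $\varsigma^{-1}$ | $\varsigma^{-2}$ | $\varsigma^{-2}$ |
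| $\operatorname{Re}\tau\ge1$ | $\lvert\tau\rvert$ | $\lvert\tau\rvert^4$ | $\lvert\tau\rvert^3$ | $\lvert\tau\rvert^4$ |

For small $\kappa$ we have $\varepsilon m\lesssim D^{-1}$ and $m(\varepsilon s')\lesssim m(\varepsilon s)e^{C|s-s'|/D}$.

For a half-integer $\alpha$, let $B^\alpha$ consist of the functions of mean zero with finite norm
$$\sup_j2^{j\alpha}\big\|\mathbf 1_{[2^j,2^{j+1})}(\sqrt L)v\big\|_0.$$
This is the real interpolation space between $X^{\alpha-1/2}$ and $X^{\alpha+1/2}$. Set
$$\mathcal X=B^{15/2}\times B^{13/2}\subset X^7\times X^6,\qquad \mathcal X_-=B^{13/2}\times B^{11/2}.$$
By interpolation, the bounds (2.2) and (2.6) with $m=5,6$ also hold from $B^{15/2}$ to $B^{11/2}$.

**Proposition 4.2.** *For $D$ large and $\kappa$ small, (2.5) has holomorphic solutions $(\ell^u,y^u)$ on $\mathcal D^u$ and $(\ell^a,y^a)$ on $\mathcal D^a$. They are real on the real axis and have the same values of $\ell$ and $b$ at $s=0$. For both, $\xi=\ell-\ell_0(\tau)$ and $y$ satisfy*
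$$|\xi|\lesssim\kappa m_0,\qquad|\dot\xi|\lesssim\kappa m_1,\qquad\|y\|_{\mathcal X}\lesssim\kappa\varepsilon m, \tag{4.1}$$
*with constants independent of $D$. For real $\tau\le0$ and real $0\le\tau\le\tau_1$ respectively, also $\|V\|_8\lesssim\kappa\varepsilon m$.*

*Proof.* Write the system as
$$y'=\mathcal Jy+k,\qquad k=\big(\beta V,\ (\mathcal M-L)V+\nu'h\big),$$
$$\ddot\xi+p\dot\xi-\xi=r,\qquad r=-\tfrac12\dot\xi^2+\tfrac\kappa2\dot\ell^2-\varepsilon^{-2}\delta-\ell.$$

**Step 1. The fast equation.** The components $y_\pm=N\mp i\sqrt LV$ satisfy $y_\pm'=\pm i\sqrt Ly_\pm+k_\pm$. In $\mathcal D^a$, integrate $y_-$ from the top vertex and $y_+$ from the bottom vertex, along straight segments. In $\mathcal D^u$, integrate from infinity along rays parallel to the upper and lower edges, respectively.

All these paths have slope at least $\theta$ in absolute value. On the $j$-th dyadic block, the Duhamel kernel is therefore bounded by $e^{-c2^j|s-s'|}$. Integration gains a factor $2^{-j}$, and so
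$$\sup\|y\|_{\mathcal X}/m\lesssim\sup\|k\|_{\mathcal X_-}/m. \tag{4.2}$$

**Step 2. The slow equation.** Since $p$ solves the homogeneous equation, we take
$$\xi=p\int_0^\tau\frac{I}{e^{\ell_0}p^2}\,d\tau',\qquad I(\tau)=I_0+\int_0^\tau e^{\ell_0}p\,r\,d\tau'.$$
In $\mathcal D^u$, let $I_0=\int_{-\infty}^0e^{\ell_0}p\,r$. In $\mathcal D^a$, use the value of $I_0$ obtained for $\mathcal D^u$. This makes the slow data agree at $0$.

Suppose that $|r|\le m_2$ and $|I_0|\lesssim1$. Lemma 4.1 bounds $I/(e^{\ell_0}p^2)$ in the three regions by
$$Ce^{-\operatorname{Re}\tau/2},\qquad C(1+|\log\varsigma|),\qquad C|\tau|^2,$$
respectively. In the first region, use $I=\int_{-\infty}^\tau$. In the last, use that $\operatorname{Re}\ell_0$ increases at rate $\gtrsim|\tau|$ along rays, for large $|\tau|$. Integrating once more gives $|\xi|\lesssim m_0$ and $|\dot\xi|\lesssim m_1$.

**Step 3. The fixed point.** Consider holomorphic pairs satisfying (4.1) with a constant $M$. If $D$ is large and $\kappa$ is small in terms of $M$, then
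$$|\dot\ell|\lesssim m,\qquad \varrho\lesssim\varepsilon,\qquad \dot\xi^2\le\kappa m_2,\qquad \|N\|_6\le\kappa\min(1,m).$$
By (2.6),
$$|\varepsilon^{-2}\delta+\ell|\lesssim\kappa(1+|\ell|)\big(|\ell|+\kappa^{-1}\|N\|_6\big)\lesssim\kappa m_2.$$
Thus $|r|\lesssim\kappa m_2$ and $\|k\|_{\mathcal X_-}\lesssim\kappa\varepsilon m$, with constants independent of $M$.

Steps 1 and 2 now define a holomorphic map from the ball of radius $M$ into a ball of radius $C_0$, where $C_0$ is independent of $M$. Take $M=10C_0$. Cauchy's estimate shows that the map is a contraction on the smaller ball. It commutes with reflection in the real axis, so its fixed point is real there.

Finally, Cauchy's estimate gives $\|N'\|_6\lesssim\kappa\varepsilon m$ on the stated real intervals. The equation $\mathcal MV=N'-\nu'h$ then bounds $\|V\|_8$. ∎

The solution $(\ell^u,y^u)$ converges exponentially to the star as $s\to-\infty$. The solution $(\ell^a,y^a)$ is an adiabatic infall that we use for comparison.

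Let $(\bar\ell,\bar y)$ be either of these, and let $\Delta$ denote the difference between another solution and this one. By (2.2), (2.6) and (4.1),
$$
\begin{gathered}
\Delta V'=-\Delta N+\beta\Delta V+k_1,\qquad\Delta N'=\mathcal M\Delta V+k_2,\\
\|k\|\lesssim\kappa|\Delta b|+\kappa\varepsilon m\big(\kappa|\Delta\ell|+\|\Delta N\|_6\big),\\
\Delta b'=-\tfrac{1-\kappa}2(b+\bar b)\Delta b+O\big(\kappa|\Delta\ell|+(\varrho+\bar\varrho)\|\Delta N\|_6\big).
\end{gathered}\tag{4.3}
$$
The norm of $k$ is that of $\mathcal X_-$ in complex time, and that of $X^7\times X^6$ on the real intervals.

### 4.3. The emitted wave

**Proposition 4.3.** *At $s=0$, the difference $\Delta y=y^u-y^a$ satisfies*
$$|\Delta y|\sim\varepsilon^{3/2}e^{-\pi\omega_1/\varepsilon},\qquad|(1-\Pi_1)\Delta y|\lesssim\varepsilon|\Delta y|.$$

*Proof.* **Step 1. The limit near the singularity.** Put $H=\pi/\varepsilon$ and $\sigma=s-iH$. As $\kappa\to0$, the two domains converge to the half-planes $\operatorname{Im}\sigma<-D\mp\theta\operatorname{Re}\sigma$. By Lemma 4.1 and (4.1), $b\to2/\sigma$ locally uniformly.

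The functions $\kappa^{-1}\langle y,e_1\rangle$ are bounded and holomorphic. Any limit $(V_1,N_1)$ solves
$$V_1'=-N_1+V_1/\sigma,\qquad N_1'=\omega_1^2V_1+2f_1/\sigma,$$
with the constants evaluated at $\kappa=0$. Writing $V_1=\sigma U$, we get $N_1=-\sigma U'$ and
$$U''+U'/\sigma+\omega_1^2U=-2f_1/\sigma^2.$$

Each half-plane contains rays along which $\operatorname{Im}\sigma\to+\infty$ and rays along which $\operatorname{Im}\sigma\to-\infty$. By the asymptotics of Hankel functions, no nonzero homogeneous solution is polynomially bounded there. Hence the limit is unique. Direct substitution shows that it equals
$$U(\sigma)=-2f_1\int_0^\infty e^{-\zeta\sigma}\frac{\operatorname{arsinh}(\zeta/\omega_1)}{\sqrt{\zeta^2+\omega_1^2}}\,d\zeta,$$
taken along $\arg\zeta=\frac\pi2+\arctan\theta$ for $U^u$, and along $\arg\zeta=\frac\pi2-\arctan\theta$ for $U^a$.

The fraction in the integrand jumps by $\pi(v^2-\omega_1^2)^{-1/2}$ across the cut $\zeta=iv$, $v>\omega_1$. Therefore
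$$U^u-U^a=2\pi if_1K_0(i\omega_1\sigma), \tag{4.4}$$
where $K_0$ is the modified Bessel function. This is nonzero by Lemma 2.2.

**Step 2. A bound along the imaginary axis.** Let $s=it$ with $|t|\le H-2D$, and put $\mu(t)=(H-|t|)^{-2}$. Both solutions satisfy $|b|^2+|b'|+\varrho\lesssim\mu$ on this segment.

Using the coefficients of the solution $u$, define
$$\mathsf c=e^{-(1+\kappa)\ell/4},\qquad \hat V=\mathsf c\,\Delta V,\qquad\hat N=\mathsf c\big(\Delta N-\tfrac\beta2\Delta V\big).$$
Then $|\mathsf c|\sim(\varepsilon(H-|t|))^{-1/2}$, and (4.3) becomes $\hat y'=\mathcal J\hat y+\hat k$, where
$$\hat k=\Big(\mathsf ck_1,\ \big(\mathcal M-L-\tfrac{\beta'}2-\tfrac{\beta^2}4\big)\hat V+\mathsf c\big(k_2-\tfrac\beta2k_1\big)\Big).$$

Let
$$M=\sup_t e^{\omega_1(H-|t|)}\|\hat y(it)\|_{\mathcal X}.$$
The slow differences vanish at $0$, and $|b|\lesssim1/D$. Integrating the last equation of (4.3) from $0$ gives
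$$|\mathsf c|(|\Delta\ell|+|\Delta b|)\lesssim Me^{-\omega_1(H-|t|)}.$$
Consequently $\|\hat k\|_{\mathcal X_-}\lesssim\mu Me^{-\omega_1(H-|t|)}$.

Apply Duhamel's formula to $\hat y_-$ from the top of the segment, and to $\hat y_+$ from the bottom. The kernel is $e^{-\sqrt L|t-t'|}$. The first mode contributes at most $CM\int\mu$ to $M$. The other modes contribute at most $CM\sup\mu$, by the spectral gap and the dyadic estimate used for (4.2).

For large $D$ these terms are absorbed. The endpoint values then give
$$M\le C_D\,\kappa\varepsilon^{-1/2}.$$
We now fix $D$. At $t=0$, the same formula and the gap $\omega_2>\omega_1$ give
$$\|(1-\Pi_1)\hat y(0)\|_{\mathcal X}\lesssim Me^{-\omega_1H}\Big(e^{-cH}+\sup_te^{-c|t|}\mu(t)\Big)\lesssim\varepsilon^2Me^{-\omega_1H}. \tag{4.5}$$

**Step 3. The lower bound.** For $t\ge0$, set $\psi(t)=e^{\omega_1(H-t)}\langle\hat y_-(it),e_1\rangle$. Then $|d\psi/dt|\lesssim\mu M$, so
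$$\psi(0)=\psi(H-D')+O(M/D').$$
Use (4.4) and the asymptotics $K_0(x)\approx\sqrt{\pi/2x}\,e^{-x}$ and $K_0'\approx-K_0$. For large fixed $D'$ and small $\kappa$, they give
$$|\psi(H-D')|\ge c\,\kappa\varepsilon^{-1/2},$$
with $c$ independent of $D'$. Choosing $D'$ large yields $|\psi(0)|\sim\kappa\varepsilon^{-1/2}\sim\varepsilon^{3/2}$.

At $s=0$, $\hat y$ is real, $\mathsf c\sim1$ and $\beta=O(\varepsilon)$. Together with (4.5), this proves the proposition. ∎

## 5. Bouncing solutions

**Proposition 5.1.** *Let $\kappa$ be small. Suppose that a real solution of (2.5) satisfies*
$$|\ell-\ell^u|+|b-b^u|+|y-y^u|\le e^{-2\pi\omega_1/\varepsilon}\qquad\text{at }s=0.$$
*Then it exists on an interval $[0,s_3]$, on which $\|\eta\|_8\lesssim\sqrt\varepsilon$ and*
$$\max\ell=4\pi\omega_1/\varepsilon+4\log(1/\varepsilon)+O(1).$$
*At $s=s_3$, we have $\ell=\sqrt\varepsilon$, $-b\sim\varepsilon^{3/2}$ and $|y|\lesssim\varepsilon^2$.*

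*Proof.* Since the solution $u$ has energy $E_*$, the difference $E-E_*$ is exponentially small. We use Lemma 2.4 for continuation throughout.

**Step 1. Amplification.** Let $\Delta$ denote the difference from the solution $a$. Put
$$Z_j=Z_j(\Delta y),\qquad Z=Z_6,\qquad S=\varepsilon|\Delta\ell|+|\Delta b|.$$
Initially $Z\sim Z_0\sim\varepsilon^{3/2}e^{-\pi\omega_1/\varepsilon}$, and $S/Z$ is exponentially small.

Work on a subinterval of $0\le\tau\le\tau_1$ where $S\le Z\le\varepsilon$, and where each $Z_je^{-(1+\kappa)\ell/4}$ stays within a factor $2$ of its initial value. Then $Z\ge\varepsilon^2$ is possible only when $\ell\gtrsim1/\varepsilon$. Using (4.1), Cauchy's estimate for $\ddot\xi$, and (4.3), we obtain
$$\ell\sim(1+\tau)^2,\qquad b\sim\varepsilon(1+\tau),\qquad \varrho\lesssim\varepsilon^2(1+\tau)^2\lesssim\varepsilon,\qquad|b'|\lesssim\kappa+Z.$$

Lemma 2.3(b), with (2.6) and (4.3), gives
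$$|(\log Z_j)'-\beta/2|\lesssim\kappa+Z,\qquad j=0,6.$$
The interval has length $O(\varepsilon^{-3/2})$. Where $Z\ge\varepsilon^2$, the quantity $Z$ grows exponentially in $\ell$ and $b\sim\sqrt\varepsilon$. Thus $\int(\kappa+Z)\,ds\lesssim\sqrt\varepsilon$, and
$$Z_j(s)=Z_j(0)\,e^{(1+\kappa)(\ell(s)-\ell(0))/4}\big(1+O(\sqrt\varepsilon)\big). \tag{5.1}$$

Since $b+\bar b>0$, (4.3) also gives $S'\lesssim\varepsilon S+\varepsilon^2(1+\tau)^2Z$. By (5.1),
$$\frac SZ\lesssim\frac{S(0)}{Z(0)}+\varepsilon(1+\tau)^2\int_0^\tau e^{C(\tau-\tau')-c(\tau^2-\tau'^2)}d\tau'\lesssim\sqrt\varepsilon.$$
The assumptions therefore persist until $Z=\varepsilon$. By the choice of $\tau_1$, this happens at some $s_1<\tau_1/\varepsilon$, and
$$\ell(s_1)=4\pi\omega_1/\varepsilon+2\log(1/\varepsilon)+O(1). \tag{5.2}$$

By Proposition 4.3 and (5.1), $Z_6/Z_0=\omega_1^6(1+O(\sqrt\varepsilon))$ at $s_1$. Replacing $(\mathcal L,\beta)$ by $(L,0)$ changes these norms by a factor $1+O(\sqrt\varepsilon)$. Since $\omega_1$ is the lowest frequency, this ratio forces $|(1-\Pi_1)\Delta y|\lesssim\varepsilon^{1/4}Z$. Also $|y^a|\lesssim\varepsilon^{5/2}$. Hence
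$$|y(s_1)|\sim\varepsilon,\qquad|(1-\Pi_1)y(s_1)|\lesssim\varepsilon^{5/4}. \tag{5.3}$$

**Step 2. The equations during the bounce.** Let $\Pi_{\mathcal C}$ project onto the modes in $\mathcal C$, and put
$$\Pi^\perp=\Pi-\Pi_{\mathcal C},\qquad y_{\mathcal C}=\Pi_{\mathcal C}y,\qquad\zeta=L^{-1}N,\qquad\mathcal T=\Pi D^2F(1).$$
Since $F$ is a gradient, $\langle\mathcal T[\cdot,\cdot],\cdot\rangle$ is totally symmetric on functions of mean zero.

There is a bounded quadratic map $\chi$ from the range of $\Pi_{\mathcal C}$ into $\Pi^\perp(X^8\times X^7)$ such that
$$D\chi(y_{\mathcal C})\mathcal Jy_{\mathcal C}=\mathcal J\chi(y_{\mathcal C})-\big(0,\Pi^\perp\mathcal T[\zeta_{\mathcal C},V_{\mathcal C}]\big). \tag{5.4}$$
Indeed, diagonalize $\mathcal J$ on the finite-dimensional range. Each monomial in (5.4) then requires inverting $L-(\omega_j\pm\omega_k)^2$ on the range of $\Pi^\perp$, which (2.4) permits. Put $r=y-y_{\mathcal C}-\chi(y_{\mathcal C})$.

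For a large constant $M$, we work under the assumptions
$$0\le s-s_1\le\varepsilon^{-1/2}\log^2\varepsilon,\qquad|b|+|y|\le M\sqrt\varepsilon,\qquad|y|\ge\varepsilon/M,\qquad|r|\le|y_{\mathcal C}|. \tag{5.5}$$
Constants in the error terms may depend on $M$. Under (5.5),
$$\nu=\nu(s_1)+O(\varepsilon^{3/2}),\qquad|b'|\lesssim\varepsilon,\qquad\eta=\zeta+O(\varepsilon),\qquad\nu'h=O(\varepsilon|y|).$$
Both $\mathcal M$ and $\mathcal L$ equal $L-\mathcal T[\zeta,\cdot]+O(\varepsilon)$.

Define
$$\mathcal H=\|V\|_0^2+\langle\zeta,N\rangle+\tfrac23\langle\mathcal T[\zeta,\zeta],\zeta\rangle-\beta\langle\zeta,V\rangle .$$
Then $\mathcal H\sim|y|^2\sim|y_{\mathcal C}|^2$, with constants independent of $M$. From (2.5),
$$\zeta'=V+O(\sqrt\varepsilon|y|),\qquad\langle\zeta,V\rangle'=\|V\|_0^2-\langle\zeta,N\rangle+O(\sqrt\varepsilon|y|^2).$$
When we differentiate $\mathcal H$, the terms $\pm2\langle\mathcal T[\zeta,V],\zeta\rangle$ cancel. This leaves
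$$\mathcal H'=(\beta+O(\varepsilon))\mathcal H. \tag{5.6}$$
Expanding the energy (2.7) gives
$$b^2+\mathcal H=b_*^2+O(\varepsilon^{3/2}),\qquad b_*^2:=2\Omega^2\nu(s_1)\sim\varepsilon. \tag{5.7}$$

Homogeneity gives $D^2F(1)[1,v]=3Lv+O(\kappa\|v\|_8)$. By symmetry, it follows that
$$\delta=-\nu\Omega^2+\tfrac32\langle\zeta,N\rangle+O(\varepsilon^{3/2}).$$
Set $\tilde b=b-\frac34\langle\zeta,V\rangle=b+O(\varepsilon)$. Then (5.7) implies
$$\tilde b'=-\tfrac12b^2+\nu\Omega^2-\tfrac34\mathcal H+O(\varepsilon^{3/2})=-\tfrac14\mathcal H+O(\varepsilon^{3/2}). \tag{5.8}$$

Finally, $y_{\mathcal C}'=\mathcal Jy_{\mathcal C}+O(\sqrt\varepsilon|y|)$. Since $\chi$ takes values in $X^8\times X^7$, we have in $X^6$
$$\Pi^\perp\mathcal LV=\mathcal Lr_V+L\chi_V-\Pi^\perp\mathcal T[\zeta_{\mathcal C},V_{\mathcal C}]+O(|y||r|+\varepsilon|y|).$$
By (5.4), $r$ solves (2.8) with $|k|\lesssim|y||r|+\varepsilon|y|$. Lemma 2.3(b) and (5.6) now give
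$$\Big(\frac{Z_6(r)}{\sqrt{\mathcal H}}\Big)'\lesssim\sqrt{\mathcal H}\,\frac{Z_6(r)}{\sqrt{\mathcal H}}+\varepsilon. \tag{5.9}$$

**Step 3. The bounce.** Equations (5.6)–(5.8) give three successive stages.

- While $\mathcal H\le\frac12b_*^2$, we have $b\ge0.7b_*$. Thus $\mathcal H$ grows exponentially, at a rate comparable to $b_*$, until it reaches $\frac12b_*^2$.
- While $|b|\le0.8b_*$, we have $\tilde b'\le-b_*^2/13$. So $b$ reaches $-0.8b_*$ within a further time $O(1/b_*)$.
- After that, $b\le-0.7b_*$, and $\mathcal H$ decays exponentially at a rate comparable to $b_*$. Let $s_2$ be the time at which it returns to $\mathcal H(s_1)$.

The three stages last $O(\varepsilon^{-1/2}|\log\varepsilon|)$ in total, and $\int\sqrt{\mathcal H}\,ds\lesssim1$. By (5.3) and (5.9), $|r|\lesssim\varepsilon^{1/4}|y|$. All the assumptions in (5.5) are therefore improved when $M$ is large and $\kappa$ is small. So the solution reaches $s_2$.

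By (5.6), $\mathcal He^{-(1+\kappa)\ell/2}$ is constant up to a factor $1+o(1)$. Since $\mathcal H(s_1)\sim\varepsilon^2$ and $\max\mathcal H\sim\varepsilon$, we obtain
$$\max\ell=\ell(s_1)+2\log(1/\varepsilon)+O(1).$$
With (5.2), this is the asserted depth. At $s_2$ we have $\ell_2:=\ell(s_2)\sim1/\varepsilon$, $b<0$ and $|y|\sim\varepsilon$.

**Step 4. The return.** Now put $Z=Z_6(y)$ and $B=\varepsilon\min(\ell,\sqrt\ell)$. Work on an interval where
$$b<0,\qquad \ell\ge\sqrt\varepsilon,\qquad Z\le\varepsilon^{7/4}+\varepsilon^{3/4}e^{(\ell-\ell_2)/8}.$$
There $Z+\varrho=o(B)$, uniformly as $\kappa\to0$. The energy identity (2.7) gives
$$\tfrac12b^2=\nu\Omega^2-E_*\big(1-e^{-(1-\kappa)\ell}\big)+o(B^2+b^2).$$
The main term is comparable to $B^2$, so $|b|\sim B$.

By (2.5) and (2.6), the quantities $|b'|$, $\|\mathcal L'\|$ and $\|\mathcal M-\mathcal L\|$ are all $o(|b|)$. Lemma 2.3(b) yields
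$$Z'\le-\tfrac15|b|Z+C\kappa|b|,\qquad\text{hence}\qquad Z\lesssim\varepsilon e^{(\ell-\ell_2)/5}+\kappa.$$
This improves the assumed bound. The solution continues until $\ell=\sqrt\varepsilon$, and that time is $s_3$. ∎

## 6. Small perturbations of the Lane–Emden star

We now prove Theorems 1.1 and 1.2. Fix a small $\kappa>0$. In this section, constants may depend on $\kappa$.

**Step 1. Leaving the equilibrium.** Since $DF(1)$ is invertible, $v=(v_1,v_2)=(R_t,-F(R))$ is a coordinate near the star, with values in $X^7\times X^6$. It satisfies
$$\partial_tv_1=-v_2,\qquad\partial_tv_2=-DF(R)v_1.$$
Put $v_\pm=\langle\lambda v_1\mp v_2,\phi\rangle$, and let $v_c$ be the component of $v$ orthogonal to $\phi$. Initially $|v|\sim d$ and $v_+=\lambda\Lambda+O(d^2)$.

Let $\bar v$ be either zero or the solution $u$ of Proposition 4.2. Put $\Delta=v-\bar v$ and $\mu=|v|+|\bar v|+\|\bar v_1\|_8$. Near the star, (2.2) and Lemma 2.3(a) on $\phi^\perp$ give
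$$|\partial_t\Delta_\pm\mp\lambda\Delta_\pm|\lesssim\mu|\Delta|,\qquad\partial_t\sqrt{E_6(\Delta_c)}\lesssim\mu|\Delta|. \tag{6.1}$$

Take $\bar v=0$. Fix a small $c>0$, and then let $d$ be small. As long as $|v_+|\le c$ and $|v|\le C_1(d+|v_+|)$, the condition $|\Lambda|\ge d^{3/2}$ gives
$$\frac\lambda2\le\frac{\partial_tv_+}{v_+}\le2\lambda.$$
Therefore
$$|v_-|+|v_c|\lesssim d+\int_0^t|v|^2\lesssim d+v_+^2,$$
which improves the assumed bound on $|v|$. So $|v_+|$ reaches $c$ at a time $t_1\sim\log(1/d)$. Moreover $\int_0^{t_1}|v|\lesssim c$, and
$$(R-1,R_t)(t_1)=\frac{c\operatorname{sgn}\Lambda}{2\lambda^2}(\phi,\lambda\phi)+O(c^2). \tag{6.2}$$

**Step 2. The outward case.** Suppose that $\Lambda>0$ and that $c$ is small. By (2.3) and (6.2), the hypotheses of Proposition 3.1 hold at $t_1$, with $M$ independent of $\kappa$. This proves Theorem 1.2.

**Step 3. The inward case.** Let $\bar v$ be the solution $u$. It is nonzero, and $|\bar v|+\|\bar v_1\|_8$ decays exponentially as $t\to-\infty$. Comparing it with zero in (6.1) gives
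$$|\bar v_-(t)|+|\bar v_c(t)|=o\Big(\sup_{t'\le t}|\bar v(t')|\Big)\qquad(t\to-\infty).$$
Hence $|\bar v_+|\sim|\bar v|$ along a sequence of times tending to $-\infty$, and Step 1 applies to $\bar v$. Thus $|\bar v_+|$ increases to $c$ at a time $t_*$, and $t_*\to-\infty$ as $c\to0$.

We must have $\bar v_+(t_*)=-c$. Otherwise Proposition 3.1 would give $\ell^u<0$ at all later times, whereas $\ell^u>0$ at $s=0$.

Now suppose that $\Lambda<0$, and compare $v(t)$ with $\bar v(t+t_*-t_1)$ on $[0,t_1]$. Then $\Delta_+(t_1)=0$, and $\int\mu$ is small when $c$ is small. In (6.1), integrate $\Delta_+$ backward from $t_1$ and the other components forward from $0$. This gives
$$\sup_{[0,t_1]}|\Delta|\lesssim|\Delta(0)|\lesssim d+|\bar v(t_*-t_1)|.$$
The right side tends to zero as $d\to0$.

The part of the solution $u$ between $t_*$ and $s=0$ lies on a fixed compact interval. There (4.3), Lemma 2.3 and Gronwall's inequality keep the difference small. For small $d$, our solution therefore satisfies the hypothesis of Proposition 5.1, after a translation of $s$.

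That proposition gives parts 1 and 2 of Theorem 1.1, since $a=e^{-\ell}$ and $\varepsilon\sim\sqrt\kappa$. Let $t_r$ correspond to $s_3$. Then $\|R-1\|_8\lesssim\sqrt\varepsilon$, and
$$R_t=a^{-(1-\kappa)/2}(V-bY),\qquad -b\sim\varepsilon^{3/2},\qquad\|V\|_7\lesssim\varepsilon^2,$$
with constants independent of $\kappa$. This proves part 3. ∎

## References

1. G. Chen and Z. Lin, *Collapse of white dwarfs above the Chandrasekhar mass*, arXiv:2609.34075.
2. G. Chen and Z. Lin, *Global expansion and long-range asymptotics for radial Euler–Poisson flows with general pressure laws*, arXiv:2612.19389.
3. G. Chen and Z. Lin, *Analytic unstable manifolds and energy rigidity for radial motions of Euler–Poisson stars*, arXiv:2612.47293.
4. M. Cheng, X. Cheng and Z. Lin, *Expanding solutions near unstable Lane–Emden stars*, Comm. Math. Phys.; arXiv:2305.10218.
5. G. Da Prato and P. Grisvard, *Équations d'évolution abstraites non linéaires de type parabolique*, Ann. Mat. Pura Appl. 120 (1979).
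6. V. Gelfreich and V. Lazutkin, *Splitting of separatrices: perturbation theory and exponential smallness*, Russian Math. Surveys 56 (2001).
7. P. Goldreich and S. Weber, *Homologously collapsing stellar cores*, Astrophys. J. 238 (1980).
8. O. Gomide, M. Guardia, T. Seara and C. Zeng, *On small breathers of nonlinear Klein–Gordon equations via exponentially small homoclinic splitting*, arXiv:2107.14566.
9. Y. Guo, M. Hadžić and J. Jang, *Continued gravitational collapse for Newtonian stars*, Arch. Ration. Mech. Anal. 239 (2021).
10. Y. Guo, M. Hadžić, J. Jang and M. Schrecker, *Gravitational collapse for polytropic gaseous stars: self-similar solutions*, Arch. Ration. Mech. Anal. 246 (2022).
11. M. Hadžić and J. Jang, *Nonlinear stability of expanding star solutions of the radially symmetric mass-critical Euler–Poisson system*, Comm. Pure Appl. Math. 71 (2018).
12. J. Jang, *Nonlinear instability theory of Lane–Emden stars*, Comm. Pure Appl. Math. 67 (2014).
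13. T. Kato, *Abstract Differential Equations and Nonlinear Mixed Problems*, Lezioni Fermiane, Pisa, 1985.
14. S.-S. Lin, *Stability of gaseous stars in spherically symmetric motions*, SIAM J. Math. Anal. 28 (1997).
15. Z. Lin and X. Wu, *On the nonlinear instability of nonrotating stars*, arXiv:2608.08335.
16. J.-L. Lions and E. Magenes, *Non-Homogeneous Boundary Value Problems and Applications*, Vol. I, Springer, 1972.
17. G. Szegő, *Orthogonal Polynomials*, 4th ed., Amer. Math. Soc., 1975, §§4.24 and 8.21.
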